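\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\I}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\loss}{loss}

\begin{document}

\title[Density of hyperbolicity for real exponents]{Hyperbolic maps are dense in the family $|x|^r+c$ for every large real exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

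\begin{abstract}
Hyperbolic parameters are known to be dense in the family $f_c(x)=|x|^r+c$ when $r$ is an even integer, and the proofs use that $f_c$ is then a polynomial. We show that they are dense for every sufficiently large real $r$. We work with a \emph{pruned} complex extension of $f_c$. We construct a norm on quadratic differentials which is contracted in spite of the pruning, and we locate where the contraction takes place. This replaces both complex bounds and the holomorphic pullback argument.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Density of hyperbolicity in the real quadratic family was proved by Lyubich \cite{Ly} and by Graczyk and \'Swi\c{a}tek \cite{GS}. Kozlovski, Shen and van Strien \cite{KSvS} extended it to a class of real polynomials which includes $x^r+c$ for all even $r$. These proofs construct a quasiconformal conjugacy by pulling back, and then deform it with the Measurable Riemann Mapping Theorem. Both steps require a map which is holomorphic at its critical point.

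The problem makes equally good sense for
\[
f_c(x)=|x|^r+c,\qquad c\in\R,
\]
with any real exponent $r>1$. The real theory, including absence of wandering intervals and real bounds, holds for all exponents \cite{dMvS,Ma,vSV}. Much less is known about the parameter line. Levin, Shen and van Strien \cite{LSvS} obtained transversality at periodic critical orbits when $r$ is large in terms of the period. Gorbovickis and Yampolsky \cite{GY} treated renormalization of bounded type for $r$ close to an even integer. Shen's approach to density in the $C^2$ topology \cite{Sh} uses local perturbations, which are not available inside a given family. To our knowledge, density of hyperbolicity in the family $f_c$ was not known for any exponent other than the even integers.

Call $c$ \emph{hyperbolic} if the orbit of $0$ under $f_c$ tends to infinity or to a cycle whose multiplier lies in $(-1,1)$.

\begin{thmx}[Density of hyperbolicity]\label{thmA}
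There exists $r_0$ such that for every real $r\ge r_0$ the hyperbolic parameters of the family $f_c(x)=|x|^r+c$ form an open and dense subset of $\R$.
\end{thmx}

There is no restriction on the combinatorics. The number $r_0$ comes from the elementary estimates of Section~\ref{sec:contr}; we have not computed it. The method does not cover small exponents.

The main tool is a contraction principle. Write $[x]=1/(z-x)$. Let $\QQ$ be the space of finite sums $q=\sum\rho_i[x_i]$ with $x_i,\rho_i\in\R$ and $\sum\rho_i=\sum\rho_ix_i=0$. These are the integrable real quadratic differentials with real poles, and we put $\|q\|=\iint_\C|q|$. For $f=f_c$, define a linear operator by
\[
f_*[0]=0,\qquad f_*[x]=\frac{[f(x)]-[c]}{f'(x)}\quad(x\ne0).
\]
For the pairing $\langle q,v\rangle=\sum\rho_iv(x_i)$, this is the transpose of the pullback of vector fields $f^*v=(v\circ f-v(c))/f'$, where $f^*v(0)=0$. Since $f^*1=0$ and $f^*x=x/r$, it preserves $\QQ$. For even $r$ it is the usual push-forward, and $\|f_*q\|\le\|q\|$ by the triangle inequality \cite{DH}. For other $r$ that argument is not available.

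\begin{thmx}[Contraction]\label{thmB}
There is a norm $N$ on $\QQ$, invariant under real affine changes of coordinate and with $\|q\|\le N(q)\le3\|q\|$, such that $N(f_*q)<N(q)$ for all $r\ge r_0$, all $c\in\R$ and all $q\neq0$.
\end{thmx}

One consequence is a form of Sullivan's pullback argument \cite{Su}. Let $c<0$ and let $h$ be an increasing homeomorphism of $\R$ fixing $0$ and $c$. There are a unique homeomorphism $\sigma h$ of the same kind and a unique $\lambda>0$ with
\begin{equation}\label{eq:sigma}
h\circ f_c=g\circ\sigma h,\qquad g(x)=\lambda|x|^r+c .
\end{equation}

\begin{thmx}[Pullback argument]\label{thmC}
Let $r\ge r_0$. If $h$ is quasisymmetric, then the maps $\sigma^mh$, $m\ge0$, are uniformly quasisymmetric.
\end{thmx}

\subsection{Notation and terminology}
We write $\HH$ for the upper half-plane, with the metric $|dz|/\Im z$, and $c_n=f^n(0)$. The letters $C$ and $\kappa$ denote large and small positive constants. An interval $J$ is \emph{$\xi$-well inside} $T$ if both components of $T\setminus J$ have length at least $\xi|J|$. For $I=(a,b)$ we put $D_\theta(I)=\{z:|\arg\frac{z-a}{b-z}|<\theta\}$; for a half-line, $D_\theta(I)$ is the sector of half-angle $\theta$ around it. By the Schwarz lemma, a real inverse branch $\phi$ of $f$ defined on $I$ maps $D_\theta(I)$ into $D_\theta(\phi I)$.

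The maps $f_c$ have negative Schwarzian derivative. We freely use the Koebe and minimum principles, and the fact that inverse branches do not increase Poincar\'e length \cite{dMvS}.

\section{Organisation of the paper and outline of the ideas}

Clark and van Strien \cite{CvS} showed that complex methods do not require a proper complex extension of an interval map. They keep only a part of the complex dynamics attached to the real line, and deal separately with the discontinuities which this pruning creates. Our construction resembles theirs in this respect. Their theorems concern analytic maps, and we do not use them.

In Part A we prune the extension of $|x|^r+c$ by removing a thin double sector around the imaginary axis. On what remains the map is a covering, and the triangle inequality applies. The removed sector contributes an extra term to $f_*q$. We show that this term costs less than the mass which the sector carried, provided that mass is measured by majorants of $|q|$ which satisfy a Harnack inequality.

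In Part B we suppose that an interval $\I$ contains no hyperbolic parameter, and proceed as follows.
\begin{enumerate}
\item If the critical value lay in a very small gap of an invariant set, it would cross that gap quickly as $c$ varies. So this does not happen in $\I$.
\item A similar estimate excludes long saddle-node cascades. It follows that all maps in $\I$ have bounded geometry, and are quasisymmetrically conjugate on their postcritical sets.
\item Under bounded geometry, repeated push-forwards of a differential tend to zero. Pulling back the conjugacy then shows that $\I$ is a point.
\end{enumerate}

Several ingredients have precedents. Transversality is derived from contraction of the push-forward by Tsujii \cite{Ts}, Levin \cite{Le} and Epstein \cite{Ep}, and an infinitesimal pullback argument is central to \cite{ALM,CvS}. The alternative between large bounds and essentially bounded geometry is due to Lyubich \cite{Ly} and Shen \cite{Sh}, and the real arguments of Section~\ref{sec:geom} follow their pattern. Step (3) is modelled on McMullen's proof that invariant line fields do not exist \cite{McM}. The main differences with \cite{Ly,GS,KSvS} are that we use no complex puzzle, and that we never construct a conjugacy between maps with unbounded geometry.

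\part*{Part A: Pruned power maps and their push-forward}

\section{The pruned extension}

Let $\gamma_0\ge10$ be an absolute constant, to be fixed in Section~\ref{sec:contr}. Write
\[
r/2=2n+\gamma,\quad n\in\mathbb N,\quad\gamma_0\le\gamma<\gamma_0+2,\qquad L=\pi/r,\qquad H=\gamma L .
\]
We choose $r_0$, after $\gamma_0$, so that $H$ is smaller than a suitable absolute constant.

\begin{defn}[Pruned extension]
The \emph{pruned extension} of $f=f_c$ is the map $F(z)=F(-z)=z^r+c$, defined for $z\neq 0$ with $|\arg z|<2nL=\pi/2-H$.
\end{defn}

On $\HH$ the map $F$ has $4n$ inverse branches $\phi$. Each is univalent with values in $\HH$ or $-\HH$. We put $F_*q=\sum_\phi(q\circ\phi)\,\phi'^2$.

We use the coordinate $\zeta=x+iy$, with $z=ie^\zeta$ in the source and $Z=c-e^{r\zeta}$ in the target. The upper half of the removed sector is $|y|\le H$, and the target plane slit along $[c,\infty)$ is $|y|<L$. For $q\in\QQ$ put
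\[
Q(\zeta)=z^2\bigl(q(z)+q(-z)\bigr),\qquad|y|<\pi/2 .
\]

\begin{lem}[The pruning term]\label{lem:S}
For non-real $Z$,
\[
f_*q(Z)=F_*q(Z)+\frac{\gamma\,S(\zeta)}{r^2(Z-c)^2},
\]
where $S$ is holomorphic near $|y|\le L$. Both $Q$ and $S$ are real on $\R$, and:
\begin{enumerate}
\item for each $x$, the mean of $S(x+iy)$ over $|y|<L$ equals the mean of $Q(x+iy)$ over $|y|<H$;
\item $\gamma\Im S(x+iL)=\Im Q(x+iH)$;
\item $S(\zeta)=\int Q(\zeta+\tau)\,d\nu(\tau)$ for a real signed measure $\nu$ on $\R\cup i[-H,H]$ of total mass one, with $\int e^{|\tau|/H}d|\nu|\le4$.
\end{enumerate}
\end{lem}

\begin{proof}
For $x_i\ne0$ put $a_i=\rho_ix_i$ and $t_i=\log|x_i|$. Using $\sum a_i=0$ one computes
\[
Q=\sum a_i\tanh(\zeta-t_i),\qquad r^2(Z-c)^2f_*q=\frac r2\sum a_i\tanh\frac r2(\zeta-t_i).
\]
Both functions decay exponentially along $\R$. The derivative of $k\tanh kx$ has Fourier transform $\pi s/\sinh(\pi s/2k)$. So the second function is obtained from $Q$ by the Fourier multiplier $m_{r/2}$, where $m_a(s)=\sinh(aLs)/\sinh(Ls)$. Apply $n$ times the identity
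\begin{equation}\label{eq:peel}
m_a(s)=2\cosh((a-1)Ls)+m_{a-2}(s).
\end{equation}
The cosh terms give the translates $Q\bigl(\zeta\pm i(\pi/2-(2k+1)L)\bigr)$, $0\le k<n$. Their sum is $\sum_{F(z)=Z}z^2q(z)=r^2(Z-c)^2F_*q$. The remainder is $\gamma S$, where $\gamma\widehat S=m_\gamma\widehat Q$.

Taking the mean over $|y|<b$ has multiplier $\sinh(bs)/(bs)$, and taking the imaginary part at height $b$ has multiplier $i\sinh(bs)$. This gives (1) and (2).

For (3), continue with \eqref{eq:peel} until the index $a$ lies in $(-1,1]$. This produces at most $\gamma+1$ translates by points of $i[-H,H]$. The last multiplier $m_a$ is, up to sign, the transform of a positive measure on $\R$ (harmonic measure on one side of a strip). That measure integrates $\cosh(t/L)$ to $\sin|a|/\sin1\le1$. Dividing by $\gamma$ gives (3).
\end{proof}

\section{A norm defined by majorants}

\begin{defn}[Weights]
A \emph{weight} is a positive integrable function $w$ on $\C\setminus\R$ with $w(\bar z)=w(z)$, such that on $\HH$ the function $\log w$ is subharmonic and $\log((\Im z)^2w)$ is $4$-Lipschitz for the hyperbolic metric. We put $\|w\|=\iint_\C w$ and
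\[
N(q)=\inf\{\|w\|: w\text{ is a weight and }|q|\le w\}.
\]
\end{defn}

\begin{lem}\label{lem:weights}
Sums of weights are weights. If $w$ is a weight and $\phi\colon\HH\to\pm\HH$ is univalent, then $\phi^*w=(w\circ\phi)|\phi'|^2$, extended by symmetry, is a weight. The function $N$ is an affinely invariant norm, and $\|q\|\le N(q)\le3\|q\|$.
\end{lem}

\begin{proof}
Both conditions on the logarithm are preserved by sums and integrals. Let $t\le1$ be the hyperbolic derivative of $\phi$. Pick's inequality states that $|a_2|\le2t(1-t)$ for a univalent self-map $tz+a_2z^2+\cdots$ of the disc \cite{Po}. In invariant form it reads $|\nabla\log t|\le2(1-t)$. So the gradient of $\log((\Im z)^2\phi^*w)$ is at most $4t+4(1-t)=4$, and $\phi^*w$ is a weight.

For $a\in\HH$, the function $|z-\bar a|^{-4}$ on $\HH$ defines a weight, and its integral over $\HH$ is $\pi/(4(\Im a)^2)$. Taking absolute values in the reproducing formula \cite{Ah}
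\[
q(z)=\frac{12}\pi\iint_\HH\frac{(\Im a)^2\,q(a)}{(z-\bar a)^4}\,dA(a)
\]
gives $N(q)\le3\|q\|$. The other assertions are clear.
\end{proof}

For $x<y$ and $0<u<1$, consider the \emph{three-point differential}
\[
\tau=[(1-u)x+uy]-(1-u)[x]-u[y].
\]
Direct integration gives the first formula below. The second holds when the three points move with velocity $v$.
\begin{equation}\label{eq:three}
N(\tau)\le C(y-x)\,u(1-u)\log\frac1{u(1-u)},\qquad\langle\tau,v\rangle=(y-x)\,\dot u .
\end{equation}

\section{The push-forward does not increase the norm}\label{sec:contr}

All constants in this section are absolute and independent of $\gamma_0$. Let $w\ge|q|$ be a weight, and put
\[
W(\zeta)=|z|^2\bigl(w(z)+w(-z)\bigr).
\]
Then $|Q|\le W$, $W(\bar\zeta)=W(\zeta)$, and $\log W$ is subharmonic. On $|y|\le1/2$ the function $\log W$ is $6$-Lipschitz. By Cauchy's estimate and Lemma~\ref{lem:S}(3),
\begin{equation}\label{eq:slow}
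\begin{aligned}
W(\zeta)&=(1+O(H))W(x),&Q(\zeta)&=Q(x)+O(H)W(x)&&(|y|\le H),\\
S'(\zeta)&=O(W(x)),&S(\zeta)&=Q(x)+O(H)W(x)&&(|y|\le L).
\end{aligned}
\end{equation}
Let $W_H(x)$ and $Q_H(x)$ be the means of $W$ and $Q$ over $|y|<H$; both are real. Define the \emph{defect}
\[
e(x)=W_H(x)-|Q_H(x)|\ge0 .
\]
Since $W-|\Re Q|\ge(\Im Q)^2/2W$, we have
\begin{equation}\label{eq:defect}
e(x)\ge\frac1{2H}\int_{-H}^H\frac{(\Im Q)^2}{2W}\,dy .
\end{equation}
Finally, put
\[
\omega(Z)=\frac{\gamma\max\bigl(|S(\zeta)|,\,W(\zeta)/2\bigr)}{r^2|Z-c|^2},\qquad F_*w=\sum_\phi\phi^*w,\qquad w'=F_*w+\omega .
\]

\begin{prop}\label{prop:contr}
The functions $\omega$ and $w'$ are weights, $|f_*q|\le w'$, and
\[
\|w\|-\|w'\|\ge\frac H{10}\int_\R e(x)\,dx .
\]
\end{prop}

\begin{proof}
Put $M=\max(|S|,W/2)$. Then $\log M$ is subharmonic, and by \eqref{eq:slow} it is $C$-Lipschitz in $\zeta$. We have $(\Im Z)^2\omega=\gamma r^{-2}\sin^2(ry)M$. In the hyperbolic metric $r|d\zeta|/|\sin ry|$, the logarithm of this function has gradient at most $2+C/r\le4$. So $\omega$ is a weight. By Lemmas~\ref{lem:weights} and~\ref{lem:S}, $w'$ is a weight which dominates $|f_*q|$.

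As $\|F_*w\|$ is the mass of $w$ outside the removed sector,
\begin{equation}\label{eq:balance}
\|w\|-\|w'\|=2H\int(W_H-M_L)\,dx,
\end{equation}
where $M_L(x)$ is the mean of $M$ over $|y|<L$.

If $|Q(x)|<\frac34W(x)$, then \eqref{eq:slow} gives $M_L\le\frac45W_H\le W_H-e/10$. Otherwise, on the vertical segment through $x$, the function $\Re S$ has constant sign and modulus at least $\frac23W(x)$. Hence $M=|S|\le|\Re S|+(\Im S)^2/W(x)$ there. By Lemma~\ref{lem:S}(1), the mean of $|\Re S|$ is $|Q_H|=W_H-e$. In both cases
\begin{equation}\label{eq:cases}
M_L(x)\le W_H(x)-\frac{e(x)}{10}+\frac1{2L}\int_{-L}^L\frac{(\Im S)^2}{W(x)}\,dy .
\end{equation}

It remains to bound the last term. Let $V=\Im Q$ and $\mathcal E=\iint_{|y|<H}V^2/W(x)$. By \eqref{eq:defect}, $\mathcal E\le CH\int e$. By Lemma~\ref{lem:S}(2), on $0<y<L$ we have
\[
\gamma\Im S(\zeta)=V(\zeta+i(H-L))-U(\zeta),
\]
where $U$ is the bounded harmonic function equal to $V(x+i(H-L))$ on $y=0$ and to zero on $y=L$. The Poisson kernel of this strip decays exponentially on the scale $L$. Using this, and then the mean value property on discs of radius $L$, we get
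\[
\iint_{0<y<L}\frac{U^2}{W(x)}\le CL\int\frac{V(x+i(H-L))^2}{W(x)}\,dx\le C\mathcal E .
\]
Therefore $\gamma^2\iint_{|y|<L}(\Im S)^2/W(x)\le C_1H\int e$, with $C_1$ absolute. Now \eqref{eq:balance} and \eqref{eq:cases} give
\[
\|w\|-\|w'\|\ge\Bigl(\frac15-\frac{C_1}\gamma\Bigr)H\int e .
\]
We take $\gamma_0=\max(10,10C_1)$.
\end{proof}

In particular the \emph{loss} of $q$, defined by $\loss(q)=N(q)-N(f_*q)$, is non-negative.

\section{Where the loss takes place}

From now on $r\ge r_0$ is fixed, and constants may depend on it. Given a weight $w\ge|q|$, call $x\in\R$ \emph{$\eta$-flat} if
\[
\int_{x-1/\eta}^{x+1/\eta}e\le\eta\,W(x).
\]

\begin{lem}\label{lem:flat}
Suppose that $x_k$ is $\eta_k$-flat for $(q_k,w_k)$, and $\eta_k\to0$. Translate $x_k$ to $0$ and normalise by $W_k(0)=1$. Then along a subsequence $Q_k\to\pm1$ and $\omega_k(Z)\to\gamma r^{-2}|Z-c|^{-2}$, locally uniformly.
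\end{lem}

\begin{proof}
By the Lipschitz condition, a subsequence of $(Q_k,W_k)$ converges locally uniformly. The limit has zero defect. So $Q$ is real on $|y|<H$, hence constant, and $W=|Q|=1$ there. By Lemma~\ref{lem:S}(3), $S_k$ tends to the same constant as $Q_k$.
\end{proof}

The Lipschitz condition gives, for $|z|\le R\delta$,
\begin{equation}\label{eq:harnack}
w(z)\le C_R\,\delta^6w(i\delta)\,|\Im z|^{-6},\qquad\text{where }2\delta^2w(i\delta)=W(\log\delta).
\end{equation}
We combine this with a standard remark. If $\Phi$ is holomorphic near the closed unit disc and $|\Phi|\le|\Im z|^{-6}$ on the unit circle, then
\begin{equation}\label{eq:max}
|\Phi|\le C\quad\text{on }|z|\le1/2 .
\end{equation}
Indeed, $|z^2-1|=2|\Im z|$ on the circle, so the maximum principle applies to $(z^2-1)^6\Phi$.

\begin{lem}\label{lem:nopoles}
For each $R\ge 1$ there is $\eta>0$ with the following property. If $q$ has no poles in $0<|z|<\delta$, or no poles in $|z|>R\delta$, then $\log\delta$ is not $\eta$-flat.
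\end{lem}

\begin{proof}
Normalise so that $\delta=1$ and $W(0)=1$. In the first case $\Phi=z^2(q(z)+q(-z))$ is holomorphic in the unit disc and vanishes at $0$. By \eqref{eq:harnack} and \eqref{eq:max} it is uniformly bounded on $|z|\le1/4$. So $Q(x)\to0$ as $x\to-\infty$, uniformly in $q$ and $w$. This is incompatible with Lemma~\ref{lem:flat}. In the second case $\Phi$ vanishes at $\infty$, and we argue with $\Phi(1/z)$.
\end{proof}

\begin{cor}[Residues are bounded by the loss]\label{cor:res}
Suppose that $q$ has no poles in $0<|z|<\delta$. Then:
\begin{enumerate}
\item $\loss(q)>0$ unless $q=0$;
\item $\delta^r|\Res_cf_*q|\le C\loss(q)$;
\item if $p=\pm\delta$ and $q$ has no other pole within distance $\xi\delta$ of $p$, then $\delta|\Res_pq|\le C_\xi\loss(q)$.
\end{enumerate}
\end{cor}

\begin{proof}
By scaling, assume $\delta=1$. Lemma~\ref{lem:nopoles} and Proposition~\ref{prop:contr} give
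\[
W(0)\le C\int e\le C\bigl(\|w\|-N(f_*q)\bigr).
\]
By construction $w'(c+i)\le CW(0)$. Apply \eqref{eq:harnack} to $w$ and to $w'$, and let $\|w\|\to N(q)$. We find that $|q(z)|$ and $|f_*q(c+z)|$ are at most $C\loss(q)|\Im z|^{-6}$ for $|z|\le2$. This gives (1). For (2) and (3), apply \eqref{eq:max} to $zf_*q(c+z)$ and to $zq(p+z)$ on suitable discs.
\end{proof}

Every $q$ satisfies the hypothesis for some $\delta$, so Theorem~\ref{thmB} is proved.

We also need a lower bound for the defect which is linear in $w$. Let $\Lambda(w)$ be the mass of the positive measure $\Delta W$ in the strip $|y|<H/2$. This quantity is non-negative and additive on weights.

\begin{lem}\label{lem:laplace}
For every weight $w\ge|q|$ we have $\Lambda(w)\le C\int e$.
\end{lem}

\begin{proof}
Consider a square $|x-x_0|<H$, $|y|<H$. If $Q_H$ has a constant sign $\chi$ on its base, then $W_H-\chi Q_H=e$ there. Otherwise $|Q_H|\le W_H/2$ on the base, because $H$ is small, and $W_H-\chi Q_H\le3e$ with $\chi=1$. The function $W-\chi\Re Q$ is non-negative and has the same Laplacian as $W$. Integrating it against the Laplacian of a cut-off function bounds the mass of $\Delta W$ in the square of half the size by $C\int_{x_0-H}^{x_0+H}e$. Now sum over $x_0\in H\mathbb Z$.
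\end{proof}

\part*{Part B: Application to the parameter line}

Every $c\ge0$ is hyperbolic, apart from one saddle-node parameter. So we only consider $c<0$. Then $f_c$ has two fixed points $\alpha<0<\beta$, and $\beta$ is repelling.

\section{Neutral cycles do not persist}

\begin{lem}\label{lem:orbit}
Suppose that the points $p_i=f^i(p)$, $0\le i<s$, are distinct and different from $0$ and $\beta$. Suppose also that
\[
(f^s)'(p)=f^s(p)/p=1+\varepsilon,\qquad0\le\varepsilon\le1/2 .
\]
Put $D=\partial_c\log|f_c^s(p)|$. Then there is $q\in\QQ$, with poles among $0,\beta,p_0,\dots,p_{s-1}$, such that
\[
\Res_pq=1/p\qquad\text{and}\qquad\loss(q)\le C(|D|+\sqrt\varepsilon).
\]
The constant is locally uniform in $c<0$.
\end{lem}

\begin{proof}
Let $a_i=1/(p\,(f^i)'(p))$ and $p_s=f^s(p)$. Then $a_0=1/p$ and $a_s=1/p_s$, and the chain rule gives $D=a_1+\dots+a_s$. For $\rho=\sum_{i<s}a_i[p_i]$ we have
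\[
f_*\rho-\rho=[p_s]/p_s-[p]/p-D[c].
\]
Pair this with the vector field $x$ and use $f^*x=x/r$. It follows that $m=\langle\rho,x\rangle$ equals $rcD/(r-1)$. Let $q$ be $\rho-m[\beta]/\beta$ plus the multiple of $[0]$ which puts it in $\QQ$. Then
\[
f_*q-q=\Bigl(\frac{[p_s]-[0]}{p_s}-\frac{[p]-[0]}p\Bigr)+q_1,
\]
where $q_1\in\QQ$ has poles only at $c,0,\beta$, and has residue $O(D)$ at $\beta$. By \eqref{eq:three}, the two terms have norms at most $C\sqrt\varepsilon$ and $C|D|$.
\end{proof}

\begin{cor}\label{cor:neutral}
Only countably many maps $f_c$, $c<0$, have a neutral cycle.
\end{cor}

\begin{proof}
If $p$ has period $s$ and multiplier $1$, then $D\ne0$ by Lemma~\ref{lem:orbit} and Theorem~\ref{thmB}. So the set $f_c^s(x)=x$ is locally an analytic graph $c=\chi(x)$. The function $\chi$ is not constant, and multiplier $1$ occurs only at its critical points, which are isolated.

A cycle of multiplier $-1$ moves analytically with $c$. If its multiplier were locally constant, analytic continuation would carry the cycle up to $c=0$; it cannot meet the critical point on the way. But $f_0$ has no such cycle.
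\end{proof}

To prove Theorem~\ref{thmA} we argue by contradiction, and make the following assumption from now on:
\[
\I\subset(-\infty,0)\text{ is a non-trivial compact interval without hyperbolic parameters.}
\]
Constants may depend on $\I$, but not on $c\in\I$.

The critical point is never periodic in $\I$, so its itinerary is constant. We recall the following facts about unimodal maps with negative Schwarzian derivative and a non-flat critical point \cite{Gu,dMvS}. If the itinerary of the critical value is periodic, there is a non-repelling cycle. If it is not, then all cycles are repelling, the preimages of the critical point are dense, and the itinerary determines the map up to conjugacy. By Corollary~\ref{cor:neutral} we are in the second case. So all $f_c$, $c\in\I$, are conjugate on $[-\beta,\beta]$.

\section{The critical value does not lie in a small gap}

\begin{prop}\label{prop:gap}
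There is $\kappa>0$ with the following property. Let $c\in\I$, and let $E\not\ni0$ be a finite set with $f_c(E)\subset E$. Then $c\notin E$, and for all $x,y\in E$ with $x<c<y$,
\[
y-x\ge\kappa\operatorname{dist}(E,0)^r .
\]
\end{prop}

\begin{proof}
We may add $\alpha$ and $\beta$ to $E$. The set $E$ moves analytically with $c\in\I$. Let $v$ be its velocity, and put $v(0)=0$ and $v(c)=1$. Then $f^*v=v$ on $E\cup\{0\}$.

Let $M$ be the maximum of $\langle q,v\rangle$ over all $q\in\QQ$ with poles in $E\cup\{0\}$ and $N(q)=1$. Let $q$ attain it. At each fixed point $p$ we have $v(p)/p=1/(rc-(r-1)p)$. So $v$ is not affine on $\{\alpha,0,\beta\}$, and hence $M\ge\kappa$.

We have $M=\langle f_*q,v\rangle$, and the poles of $f_*q$ lie in $E\cup\{c\}$. If $c\in E$, this gives $M\le MN(f_*q)<M$. So $c\notin E$.

Put $\delta=\operatorname{dist}(E,0)$ and $t=c+\delta^r\in E$. We may assume $y<t$. Define
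\[
u=\frac{c-x}{y-x},\qquad\eta=\frac{y-x}{t-x}.
\]
We must bound $\eta$ from below. Let $\tau$ be the three-point differential of $x,c,y$, and let $b=\Res_cf_*q$. The poles of $f_*q-b\tau$ lie in $E$. So by \eqref{eq:three},
\[
M\le M\bigl(1-\loss(q)+C|b|(y-x)\bigr)+|b|(y-x)|\dot u| .
\]
If $\eta\le1/2$, Corollary~\ref{cor:res} gives $|b|(y-x)\le C\eta\loss(q)$. Dividing by $\loss(q)>0$, we get $M\le C\eta(M+|\dot u|)$. So there is $\eta_0>0$ such that
\begin{equation}\label{eq:fast}
|\dot u|\ge\kappa M/\eta\qquad\text{whenever }\eta\le\eta_0 .
\end{equation}
On the other hand, \eqref{eq:three} applied to $x,y,t$ gives $|\dot\eta|\le CM$. Hence $|\dot\eta|/\eta\le C|\dot u|$ whenever $\eta\le\eta_0$.

On a parameter interval where $\eta\le\eta_0$, the function $u$ is monotone with values in $(0,1)$. So $\log\eta$ varies by at most $C$ there. It follows that if $\eta$ takes a sufficiently small value $\epsilon$ somewhere, then $\eta\le C\epsilon$ on all of $\I$. Integrating \eqref{eq:fast} then gives $1\ge\kappa|\I|/\epsilon$, which bounds $\epsilon$ from below.
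\end{proof}

In particular, $0$ is not preperiodic.

\section{The postcritical set has bounded geometry}\label{sec:geom}

\subsection{Terminology and real bounds}
A \emph{nice interval} is an interval $T=(-\delta,\delta)$ whose endpoints are preperiodic and never enter $T$. Its \emph{pullbacks} are the components of the sets $f^{-j}(T)$. If two pullbacks meet, the one with larger $j$ lies in the other. The maximal pullbacks are the \emph{landing domains}; each is mapped diffeomorphically onto $T$ by its \emph{landing map}. A landing domain is \emph{visited} if it meets the critical orbit.

The critical value lies in a landing domain $V$. Otherwise the endpoints of landing domains would accumulate on it from both sides, contrary to Proposition~\ref{prop:gap}. The interval $T'=f^{-1}(V)$ is the central domain of the first return map to $T$. We denote the central branch by $g\colon T'\to T$. We call $T$ \emph{periodic} if $T'=T$, and \emph{non-central} if $g(0)\notin T'$.

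Every landing map to $T'$ extends to a diffeomorphism onto $T$, because a pullback of $T$ of positive depth which contains $0$ lies in $T'$.

We use the following real bounds. For each $c\in\I$ there is $\xi>0$ such that:
\begin{itemize}
\item[(R1)] if $T$ is non-central, then $T''$ is $\xi$-well inside $T'$ (\cite{Ma}, \cite[Theorem A]{vSV});
\item[(R2)] if $T$ is periodic, then the landing map $V\to T$ extends to a diffeomorphism onto an interval which contains $T$ $\xi$-well inside (\cite{Su}, \cite[\S VI.2]{dMvS}).
\end{itemize}
For fixed $\xi$ these are closed conditions on $c$. By Baire's theorem we may shrink $\I$ so that one $\xi$ serves for all $c\in\I$.

A \emph{child} of $T$ is an interval $\Gamma=f^{-1}(V_1)$, where $V_1\ni c$ is mapped diffeomorphically onto $T$ by some $f^{s-1}$. The intervals $f^i(V_1)$, $0\le i<s-1$, do not contain $0$, so they are disjoint from $\Gamma$.

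\begin{lem}\label{lem:child}
Let $\Gamma$ be a child of $T$ as above, and let $U$ be a nice interval with $\Gamma\subset U\subset T$. Then the landing domain of $U$ which contains $c_s$ has Poincar\'e length at least $\kappa$ in $T$. In particular $|T'|\ge\kappa|T|$.
\end{lem}

\begin{proof}
The point $c_s$ lands in $U$, because $c$ lands in the nice interval $\Gamma$ and cannot do so earlier. Pull its landing domain back to an interval $(x,y)\ni c$ in $V_1$. The orbits of $x$ and $y$ avoid $\Gamma$, so $y-x\ge\kappa|\Gamma|^r$ by Proposition~\ref{prop:gap}. The right endpoint of $V_1$ is $c+(|\Gamma|/2)^r$. So $(x,y)$ has Poincar\'e length at least $\kappa$ in $V_1$, and the first assertion follows.

Now take $\Gamma=U=T'$. Since the landing maps extend onto $T$, no landing domain of $T'$ inside $T$ has greater Poincar\'e length than $T'$.
\end{proof}

\subsection{A nest of intervals}
Define \emph{levels} $T_0\supset T_1\supset\cdots$, starting from the periodic interval $T_0=(-\beta,\beta)$. Given $T=T_k$, there are three cases.
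\begin{enumerate}
\item[(a)] $T$ is periodic. Let $p$ be the orientation reversing fixed point of $g$, let $A=(-|p|,|p|)$, and put $T_{k+1}=A'$.
\item[(b)] $T$ is not periodic, and the $g$-orbit of $0$ stays in $T'$. Let $T_{k+1}$ be the interior of $T\cap T'\cap T''\cap\cdots$. This interval is periodic.
\item[(c)] Otherwise put $T_{k+1}=T'$.
\end{enumerate}
The definition is combinatorial, so it is respected by the conjugacies within $\I$.

We say that $T$ \emph{has space} $\xi$ if the landing maps of its visited domains extend to diffeomorphisms onto an interval which contains $T$ $\xi$-well inside. In that case, with constants depending on $\xi$,
\begin{equation}\label{eq:central}
|V|\asymp|T|^r,\qquad|g'(x)|\asymp(|x|/|T|)^{r-1}\ \text{ on }T',\qquad|g(0)|\asymp|T| .
\end{equation}
Indeed, $|V|\ge\kappa|T|^r$ by Proposition~\ref{prop:gap}. If $|V|/|T|^r$ were very large, then by the Koebe principle $g$ would extend to a contraction of $2T$ into itself. This is impossible, as all cycles repel. The estimate for $g'$ follows. If $|g(0)|/|T|$ were very small, $g$ would again have an attracting fixed point.

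Suppose that $T=S'$ is $\xi$-well inside a nice interval $S$. Then $T$ has space $\xi$. Moreover, all return domains of $T$ are $\xi'$-well inside $T$, where $\xi'$ depends only on $\xi$. This is because the corresponding pullbacks of $S$ lie in $T$.

\begin{lem}\label{lem:levels}
There is $\xi>0$ such that every level has space $\xi$ and is $\xi$-well inside the previous one. Moreover $|T_{k+1}|\ge\kappa|T_k|$.
\end{lem}

\begin{proof}
Periodic levels have space by (R2). In case (a), $|g'(p)|>1$ and \eqref{eq:central} give $|A|\asymp|T|$. Each component of $T\setminus A$ is mapped over $A$ with bounded derivative, so $A$ is well inside $T$. If $A$ is not periodic, then $g^2(0)\notin A$. There are then two \emph{side domains}, adjacent to $\partial A$, which $g^2$ maps onto $A$. They have length at least $\kappa|A|$, so $A'$ is well inside $A$.

Call a non-periodic level \emph{fresh} if it is of the form $A'$, or of the form $R''$ with $R$ non-central. By the above and (R1), a fresh level $S'$ is uniformly well inside $S$. Let $I^0$ be a fresh level with central branch $g$, and put $I^{j+1}=(I^j)'$. Either case (b) applies, or $g(0)\in I^{\ell-1}\setminus I^\ell$ for some $\ell\ge1$. In the latter case $I^{\ell+1}$ is fresh, unless the level after $I^\ell$ is periodic. So the first assertion follows from the remark before the lemma, once $\ell$ is bounded.

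Suppose that $\ell$ is large, and write $I^j=(-\delta_j,\delta_j)$. Assume that $g$ increases on $(0,\delta_1)$; otherwise work on the negative side. Then $g(\delta_{j+1})=\delta_j$ for $j<\ell$. By \eqref{eq:central} and Lemma~\ref{lem:child}, $\delta_\ell\ge\kappa\delta_0$. Pull back to $V$ the component of $I^{\ell-1}\setminus I^\ell$ which contains $g(0)$. The orbits of the resulting endpoints avoid $I^\ell$, so Proposition~\ref{prop:gap} gives $\delta_{\ell-1}-\delta_\ell\ge\kappa\delta_0$.

Thus, for every $c\in\I$, the function $\log(g_c(x)/x)$ on $[\delta_\ell,\delta_1]$ is positive, is at least $\kappa$ at both endpoints, and has minimum at most $C/\ell$. Let $c_*$ be the midpoint of $\I$, and minimise
\[
\log(g_c(x)/x)+\ell^{-1/2}(c-c_*)^2
\]
over $c\in\I$ and $x\in[\delta_\ell(c),\delta_1(c)]$. For large $\ell$ the minimum is attained at an interior point $(c,p)$. There Lemma~\ref{lem:orbit} applies, with $\varepsilon\le C/\ell$ and $|D|\le C\ell^{-1/2}$. It gives $q$ with $\Res_pq=1/p$ and $\loss(q)\le C\ell^{-1/2}$. The only poles of $q$ in $I^0$ are $0$ and $p\in I^1$, and $I^1$ is well inside $I^0$. So $\loss(q)\ge\kappa$ by Corollary~\ref{cor:res}(3). Hence $\ell$ is bounded.

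The lower bound on $|T_{k+1}|$ follows from Lemma~\ref{lem:child} in cases (a) and (c). In case (b) it follows from \eqref{eq:central}, since $g(0)\in T_{k+1}$.
\end{proof}

The levels shrink to $0$, so the critical point is recurrent. Let $\JJ_k$ be the collection of visited landing domains of $T_k$. By Lemma~\ref{lem:levels}, each member of $\JJ_{k+1}$ is uniformly well inside a member of $\JJ_k$, which we call its \emph{parent}.

\begin{prop}[Bounded geometry]\label{prop:geom}
Each member of $\JJ_{k+1}$ has length comparable to that of its parent, uniformly in $k$.
\end{prop}

\begin{proof}
Landing maps have bounded distortion. So it suffices to treat $J\in\JJ_{k+1}$ with $J\subset T_k$ and $J\ne T_{k+1}$. Pull $J$ back to $0$ along the critical orbit, from the time of its first visit to $J$. The result is a child $\Gamma$ of $T_{k+1}$. The members of $\JJ_{k+m}$ inside $T_{k+1}$ have Poincar\'e length in $T_{k+1}$ exponentially small in $m$. So by Lemma~\ref{lem:child} there is a uniform $m$ with $\Gamma\supset T_{k+m}$.

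Suppose that $|J|/|T_k|\to0$ along a sequence, and call an interval \emph{short} if its length is $o(|T_k|)$. We show that $\Gamma$ is short, which is a contradiction.

\smallskip
\noindent\emph{Claim.} Let $k\le j<k+m$, and let $X\subset T_j$ be a short pullback of $J$ containing $c_t$, $t>0$. If $j>k$, assume that $T_j$ is not periodic. Let $t'<t$ be maximal with $c_{t'}\in T_{j+1}$. Then the pullback $X_1$ of $X$ to $c_{t'}$ is short.
\smallskip

The pullback is made along inverse branches of the return map to $T_j$, the last of which is central. A single such branch keeps short intervals short. Indeed, it is a map of bounded distortion onto an interval of length $O(|T_j|^r)$, followed by an $r$-th root. In case (b) there is only one branch. In case (c), all branches but the last are non-central. After the first of them the interval is short and lies in a return domain, which is well inside $T_j$. So its Poincar\'e length in $T_j$ is small: it is deep inside the pullback of the Koebe neighbourhood of $T_j$, and this pullback lies in $T_j$. The further non-central branches do not increase that length.

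In case (a), the minimum principle gives $|g'|\ge1$ on $T_j\setminus A$. This settles the claim if $A'=A$. If not, the return map to $A$ has derivative at least $\kappa$ outside $A'$. On a side domain, $|(g^2)'|$ is bounded, has mean at least $2$, and exceeds $1$ on $\partial A$. By the minimum principle it is at least $1$ on a neighbourhood $O$ of $\partial A$ in $A$, of size $\kappa|A|$. Follow the successive pullbacks of $X$ which lie in $A$. Their lengths do not grow while they stay in $O$. The first one not contained in $O$ is still short, so it has small Poincar\'e length in $A$. We conclude as in case (c). This proves the claim.

Apply the claim repeatedly, starting with $X=J$ and $j=k$. If $t'=0$, then $X_1=\Gamma$ and we are done. This happens if $T_{j+1}\subset\Gamma$, because the orbit avoids $\Gamma$ until it visits $J$. It also happens if $T_{j+1}$ is periodic, because then $J$ contains one of the intervals $f^i(T_{j+1})$ and is visited during the first period. In the remaining case $T_{j+1}$ is a pullback of $T_{k+1}$. So it contains the short pullback $X_1$, and we can continue. The process stops after at most $m$ steps.
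\end{proof}

Let $P$ be the closure of the critical orbit. By Proposition~\ref{prop:geom}, each $\JJ_k$ is a finite cover of $P$, and
\begin{equation}\label{eq:collar}
\operatorname{dist}(P\cap J,\partial J)\ge\kappa|J|\qquad\text{for all }J\in\JJ_k .
\end{equation}

\begin{cor}\label{cor:qs}
For $a,b\in\I$ there is a quasisymmetric homeomorphism of $\R$ which sends $f_a^i(0)$ to $f_b^i(0)$ for all $i\ge0$.
\end{cor}

\begin{proof}
Replace each $J\in\JJ_k$ by the convex hull of the members of $\JJ_{k+1}$ inside it. Each hull contains boundedly many hulls of the next generation. These, and the gaps they leave, have lengths comparable to its own. So both postcritical sets are Cantor sets of bounded geometry, with the same combinatorics. The conjugacy between two such sets, extended affinely over the gaps, is quasisymmetric \cite[Chapter VI]{dMvS}.
\end{proof}

\section{Repeated push-forwards tend to zero}

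Fix $c\in\I$ and $f=f_c$. A \emph{chain} is a sequence of uniformly quasisymmetric homeomorphisms $h_j$ of $\R$, $j\ge0$, which fix $0$ and $c$ and satisfy
\[
h_{j+1}\circ f=g_j\circ h_j,\qquad g_j(x)=\lambda_j|x|^r+c .
\]
The $\lambda_j$ are bounded away from $0$ and $\infty$, and Part A applies to $g_j$ after a linear change of coordinate. Put $P_j=h_j(P)$. Constants in this section may depend on the chain.

\begin{prop}\label{prop:decay}
Let $q_0\in\QQ$ have its poles in $P_0$, and put $q_{j+1}=(g_j)_*q_j$. Then $N(q_j)\to0$.
\end{prop}

The poles of $q_j$ lie in $P_j$. Choose a weight $w_0\ge|q_0|$. Let $G_j$ be the pruned extension of $g_j$, and define $w_{j+1}=(G_j)_*w_j+\omega_j$ as in Section~\ref{sec:contr}. Write $W_j$ and $e_j$ for the associated functions. With $\omega_{-1}=w_0$, we have
\begin{equation}\label{eq:pieces}
w_j=\sum_{i=-1}^{j-1}(G_{j-1})_*\cdots(G_{i+1})_*\,\omega_i,\qquad\sum_j\int e_j<\infty .
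\end{equation}

We first show that the total mass which ever meets the removed sectors is finite. The reason is that at a flat scale $\omega_i$ looks like a double pole at the critical value. When this pole returns close to the critical point it is off centre, and this causes a loss.

\begin{lem}\label{lem:finite}
$\sum_i\int_\R W_i(x)\,dx<\infty$. In particular $\sum_i\|\omega_i\|<\infty$.
\end{lem}

\begin{proof}
For $j>i$, let $\phi_{ij}$ be the real inverse branch of $g_{j-1}\circ\dots\circ g_{i+1}$ along the orbit of $c$, extended to $\C\setminus\R$. The weight $\phi_{ij}^*\omega_i$ is one of the summands of the $i$-th term in \eqref{eq:pieces}. So Lemma~\ref{lem:laplace} gives
\begin{equation}\label{eq:sumL}
\sum_{0\le i<j}\Lambda(\phi_{ij}^*\omega_i)\le\Lambda(w_j)\le C\int e_j .
\end{equation}

Let $V_k\ni c$ be the landing domain of $T_k$, and let $s_k$ be the first return time of $0$ to $T_k$. The lengths $|h_{i+1}(V_k)|$ tend to zero, with bounded consecutive ratios. So for each $x\le0$ we can choose $k\ge1$ with $|h_{i+1}(V_k)|\asymp e^{rx}$. Put $j=i+s_k$, $\phi=\phi_{ij}$ and $a=h_j(c_{s_k})$. By \eqref{eq:central}, \eqref{eq:collar}, quasisymmetry and the Koebe principle,
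\[
|a|\asymp|h_j(T_k)|\asymp\operatorname{dist}(a,\partial h_j(T_k)),\qquad\phi(a)=c,\qquad|a\,\phi'(a)|\asymp e^{rx}.
\]
The last relation shows that, for given $i$ and $j$, the set of $x$ assigned to $j$ has bounded length.

We claim that there are $\eta,\kappa>0$ such that
\begin{equation}\label{eq:kill}
\Lambda(\phi^*\omega_i)\ge\kappa\,W_i(x)\qquad\text{whenever $x\le0$ is $\eta$-flat for $(q_i,w_i)$.}
\end{equation}
If not, take counterexamples with $\eta,\kappa\to0$. Rescale the source of $\phi$ by $|a|$ and its target by $e^{rx}$, and normalise $W_i(x)=1$. A subsequence of the maps $\phi-c$ converges to a map $\psi$ which is univalent on the union of $\C\setminus\R$ and a neighbourhood of $a=\pm1$, with $\psi(a)=0$. By Lemma~\ref{lem:flat}, $|z|^2\phi^*\omega_i$ converges locally uniformly to a positive multiple of $|z\psi'/\psi|^2$. The function $z\psi'/\psi$ has a pole at $a\neq 0$, so it is not constant. Hence the Laplacian of the limit has positive mass in every open set. This contradicts $\kappa\to0$, and proves \eqref{eq:kill}.

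The sets $P_j$ are uniformly bounded. So by Lemma~\ref{lem:nopoles} we may decrease $\eta$ until no $x>0$ is $\eta$-flat. The integral of $W_i$ over the points which are not $\eta$-flat is at most $2\eta^{-2}\int e_i$. Therefore
\[
\int W_i\le C\int e_i+C\sum_{j>i}\Lambda(\phi_{ij}^*\omega_i).
\]
Sum over $i$, and use \eqref{eq:sumL} and \eqref{eq:pieces}.
\end{proof}

It remains to deal with the mass which stays in the pruned domains for ever. Let $Y_j$ be the set of non-real points which lie in no $D_{\pi/4}(I)$, where $I$ runs over the components of $\R\setminus P_j$. Then
\begin{equation}\label{eq:Y}
\|q_j\|\le2\iint_{Y_j}|q_j| .
\end{equation}
To see this, map $(\C\setminus\R)\cup I$ conformally onto the strip $|y|<\pi$, so that $D_\theta(I)$ becomes $|y|<\theta$. The integral of the transformed $|q_j|$ along a horizontal line is an even convex function of $y$. So the mass of $D_{\pi/4}(I)$ is at most that of $D_{\pi/2}(I)\setminus D_{\pi/4}(I)$. The sets $D_{\pi/2}(I)$ are disjoint, and \eqref{eq:Y} follows.

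\begin{lem}\label{lem:escape}
Let $z_{j+1}=G_j(z_j)$ be an infinite non-real orbit with $\sin\arg z_j\to0$. Then $z_j\notin Y_j$ for all large $j$.
\end{lem}

\begin{proof}
Choose $j_0$ so that $|\sin\arg z_j|$ is very small for all $j\ge j_0$. Then $z_j$ is the image of $z_{j+1}$ under a real inverse branch of $g_j$, and $\arg(z_{j+1}-c)$ is small. Since $g_j(P_j)\subset P_{j+1}$, the Schwarz lemma shows that $z_j\in Y_j$ implies $z_{j+1}\in Y_{j+1}$. So if the lemma fails, we may assume that $z_j\in Y_j$ for all $j\ge j_0$. Then the orbit is bounded, $\Im z_j\to0$, and $\operatorname{dist}(z_j,P_j)\to0$.

Put $\Omega_j=\bigcup_{J\in\JJ_k}D_{\pi/8}(h_jJ)$, with $k$ so large that $z_{j_0}\notin\Omega_{j_0}$. For large $j$ we have $z_j\in\Omega_j$. We obtain a contradiction by showing that $z_{j+1}\in\Omega_{j+1}$ implies $z_j\in\Omega_j$.

Let $z_{j+1}\in D_{\pi/8}(h_{j+1}J)$. If $c\notin J$, then $z_j\in D_{\pi/8}(h_jI)$ for a component $I$ of $f^{-1}(J)$. Since $z_j\in Y_j$, the interval $I$ meets $P$. So it lies in a member of $\JJ_k$, as required.

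Suppose that $c\in J$. Write $h_j(T_k)=(-\delta,\delta)$, and assume by symmetry that $\Re z_j>0$. Taking $r$-th roots, and using that $\arg z_j$ is small, we find that $|\arg(\delta-z_j)|<\pi/6$. By \eqref{eq:collar}, an interval $((1-\kappa)\delta,\delta)$ is disjoint from $P_j$. Since $z_j\in Y_j$, it follows that $\delta-\Re z_j\ge\kappa'\delta$, with $\kappa'$ independent of $k$. As $\arg z_j$ is small, $z_j\in D_{\pi/8}(h_jT_k)\subset\Omega_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Regard $\omega_i$ as the density of a measure, which is transported by the maps $G_j$ as long as they are defined. Fix $\theta>0$. By the Lipschitz condition, the mass of $w_j$ in $\{|\sin\arg z|\ge\theta\}$ is at most $C_\theta\int W_j$. By Lemma~\ref{lem:finite} and the Borel--Cantelli lemma, almost every infinite orbit satisfies $\sin\arg z_j\to0$. By Lemma~\ref{lem:escape}, almost every orbit is eventually undefined or outside $Y_j$. Since $\sum\|\omega_i\|<\infty$, dominated convergence in \eqref{eq:pieces} gives $\iint_{Y_j}w_j\to0$. Now use \eqref{eq:Y} and $N\le3\|\cdot\|$.
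\end{proof}

\section{The pullback argument: proofs of Theorems \ref{thmC} and \ref{thmA}}

\begin{proof}[Proof of Theorem~\ref{thmC}]
This proof uses only Theorem~\ref{thmB}. Extend $h$ to a real-symmetric quasiconformal map with Beltrami coefficient $\mu$. For $t\in[0,1]$, let $h^t$ be the solution for $t\mu$ which fixes $0,c,\infty$. Then $h^0=\mathrm{id}$ and $h^1=h$. The velocity $v^t$ of this path has $\bar\partial v^t$ uniformly bounded \cite{Ah}. So by the Cauchy--Pompeiu formula, $|\langle q,v^t\rangle|\le K\|q\|$ for all $q\in\QQ$.

Let $v^t_m$ be the velocity of the path $\sigma^mh^t$. Differentiating \eqref{eq:sigma} shows that $v_{m+1}^t$ differs from $g^*v_m^t$ by a linear vector field, which pairs to zero with $\QQ$. Hence
\begin{equation}\label{eq:speed}
|\langle q,v^t_m\rangle|\le KN(q^{(m)})\le KN(q),
\end{equation}
where $q^{(m)}$ is the push-forward of $q$ by the $m$ power maps which occur.

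Take three equally spaced points, and let $u(t)$ be the relative position of the middle one after applying $\sigma^mh^t$. Then $u(0)=1/2$, because $\sigma(\mathrm{id})=\mathrm{id}$. By \eqref{eq:three} and \eqref{eq:speed},
\[
|\dot u|\le CK\,u(1-u)\log\frac1{u(1-u)} .
\]
So $u(t)$ stays in a compact subset of $(0,1)$ which depends only on $K$. Thus all the maps $\sigma^mh^t$ are uniformly quasisymmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The set of hyperbolic parameters is clearly open. Suppose that $\I$ exists, and take distinct $c,b\in\I$. Let $h$ be the map from Corollary~\ref{cor:qs}, followed by the linear map which makes it fix $c$. Then $h$ conjugates $f=f_c$ on $P$ to a map of the form $\lambda|x|^r+c$. Hence $\sigma^mh=h$ on $P$ for all $m$.

Use the path $h^t$ from the previous proof, and put $a_m(t)=\sigma^mh^t(c_2)$. For all $m$,
\[
a_m(0)=c_2=c\,(1-|c|^{r-1}),\qquad a_m(1)=h(c_2)=c\,(1-|b|^{r-1}).
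\]
These two numbers are different. Let $\tau_m\in\QQ$ have poles at $c$, $0$ and $a_m(t)$, with residue $1$ at the last point. By \eqref{eq:speed},
\[
|\dot a_m(t)|=|\langle\tau_m,v_m^t\rangle|\le KN(\tau_m^{(m)})\le C .
\]

We claim that $N(\tau_m^{(m)})\to0$ for each $t$. From any sequence $m\to\infty$ we can extract a subsequence along which $\sigma^{m-j}h^t$ converges to some $h_j$, for every $j\ge0$. The maps $h_j$ form a chain. For fixed $j$, the $j$-th push-forward of $\tau_m$ converges in norm to the corresponding differential $q_j$ of that chain. Further push-forwards do not increase $N$. So $\limsup N(\tau_m^{(m)})\le N(q_j)$ along the subsequence, and the claim follows from Proposition~\ref{prop:decay}.

By dominated convergence, $a_m(1)-a_m(0)\to0$. This is a contradiction.
\end{proof}

\part*{Part C: Open questions}

The assumption that $r$ is large enters only through Part A. It makes the removed sector wide compared with $\pi/r$, and yet so thin that a weight is almost constant across it.

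\begin{question}
Does Theorem~\ref{thmA} hold for all $r>1$? Is there a norm which satisfies Theorem~\ref{thmB} and Corollary~\ref{cor:res} for every $r>2$?
\end{question}

\begin{question}
For large real $r$, is almost every non-hyperbolic map $f_c$ stochastic, as in the analytic families of \cite{ALM}?
\end{question}

\end{document}
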